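\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathfrak n}
\newcommand{\J}{\mathfrak J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Jdim}{Jdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
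\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Eu}{Eu}

\begin{document}
\title{Noetherian Jacobi Algebras and Parabolic Normal Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We list all formal potentials in noncommuting variables whose Jacobi algebra has finite $\J$-dimension, and prove that these are exactly the potentials whose Jacobi algebra is noetherian. Beyond the ADE potentials of Brown and Wemyss there are precisely six families, and all six give noetherian domains of global dimension three. Three are analogues of Arnold's parabolic singularities. The other three abelianise to $E_6$ and $E_8$, and two of them are governed by Atiyah bundles on curves of genus one. For very general principal parts in the first three families we obtain unique normal forms, which contain seven, eight and nine arbitrary power series respectively.
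\end{abstract}
\maketitle

\section{Introduction}

This article extends the classification in noncommutative singularity theory from $\J$-dimension at most one to every finite $\J$-dimension. The families are introduced in \S\ref{s:fam} and the results are stated in \S\ref{s:res}. General tools are developed in \S\ref{s:lead}--\ref{s:growth}. We then show in \S\ref{s:six} that everything on the list is noetherian, and in \S\ref{s:deg}--\ref{s:class} that the list is complete. Uniqueness of normal forms is the subject of \S\ref{s:nf}.

\subsection{Beyond Dimension One}
A potential $f\in\C\langle\!\langle x_1,\dots,x_d\rangle\!\rangle$ has a Jacobi algebra $\Jac(f)$, the quotient by the closed ideal of its cyclic derivatives $\partial_kf$. Write $\J$ for the radical, and $\Jdim\Jac(f)$ for the degree of growth of $\dim\Jac(f)/\J^n$. Brown and Wemyss \cite[Problem 1.1]{BW1} ask, for each finite $\nu$, for a small set of potentials that realises all Jacobi algebras of $\J$-dimension $\nu$.

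Their main theorem concerns $\nu\le1$, and gives normal forms in Types $A$ and $D$. Type $E$ forms appear in \cite{BW2}, and Bi \cite{Bi} has determined which potentials $x^3+\cdots$ have $\Jdim\le1$, showing that all others have $\Jdim\ge3$. These papers do not say which of the remaining potentials have finite $\J$-dimension, nor what their algebras are.

\subsection{The Parabolic Families}\label{s:fam}
Set $a=xy$ and $b=xy^2$. Call a potential \emph{parabolic} if it is the sum of a principal part from Table~\ref{tab} and arbitrary terms of weight greater than $N$.

\begin{table}[ht]
\small\renewcommand{\arraystretch}{1.25}
\begin{tabular}{clccl}
\toprule
\textbf{Type}&\textbf{Principal part}&\textbf{Weights}&$N$&\textbf{Conditions}\\
\midrule
P&a cubic form in $x,y,z$&$1,1,1$&3&not in \eqref{badP}\\
X&a quartic form in $x,y$&$1,1$&4&not in \eqref{badX}\\
J&$\frac13x^3-\frac\beta2(xy)^2-\gamma xy^4-\frac\delta6y^6$&$2,1$&6&$(\gamma,\beta\delta)\ne(0,0)$, $(\gamma,\delta)\neq(\beta^2,2\beta^3)$\\[3pt]
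K&$x^3+y^5+xyxy^2$&$2,1$&7&\\
L&$x^3+y^4+a^3+\beta a^2b+\gamma ab^2+\delta b^3$&$1,0$&3&the cubic in $a,b$ is not a cube\\
M&$x^3+y^4+\beta b^2+\gamma a^2b+\delta a^4$&$0,1$&4&$(\gamma,\beta\delta)\ne(0,0)$\\
\bottomrule
\end{tabular}\\[4pt]
\caption{The parabolic families}\label{tab}
\end{table}

The excluded forms are, up to linear change of variables and cyclic equivalence,
\begin{gather}
\begin{gathered}
0,\quad x^3,\quad x^2y,\quad x^3+y^3,\quad x^2y+z^3,\quad xz^2+y^2z,\\
x^3+y^3+z^3,\quad xyz,\quad xyz+x^3,\quad xyz+x^3+y^3;
\end{gathered}\label{badP}\\
0,\quad x^4,\quad x^3y,\quad x^4+y^4,\quad (xy)^2,\quad (xy)^2+x^4.\label{badX}
\end{gather}
The first three names are those of the singularities $P_8$, $X_9$, $J_{10}$ in \cite{Ar}. Types K, L and M are invisible commutatively, since they abelianise to simple singularities.

\subsection{Main Results}\label{s:res}
Each principal part determines an explicit graded algebra $B$, its \emph{leading algebra} (\ref{setup}). In Types P, X and J this is just its graded Jacobi algebra.

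\begin{thm}[\ref{main}]\label{introA}
Let $f$ be a potential of order at least two, in any number of variables.
\begin{enumerate}
\item $\Jac(f)$ is left or right noetherian if and only if $\Jdim\Jac(f)<\infty$.
\item $1<\Jdim\Jac(f)<\infty$ if and only if $\Jac(f)$ is the Jacobi algebra of a parabolic potential.
\item If $f$ is parabolic, then $\Jac(f)$ is a noetherian domain whose $\J$-dimension and global dimension are both three. Its associated graded algebra for the weight filtration is $B$.
\end{enumerate}
\end{thm}

\begin{thm}[\ref{transversal}, \ref{nf}]\label{introB}
Fix a principal part $f_0$ in Table~\ref{tab}.
\begin{enumerate}
\item Every potential with principal part $f_0$ is equivalent to $f_0+h$, where $h$ is a formal linear combination of a fixed homogeneous basis of $B/[B,B]$ in weights greater than $N$.
\item Let $f_0$ be very general of Type \textup{P}, \textup{X} or \textup{J}, and set $\mu=8,9,10$ respectively. There are polynomials $\Omega,m_1,\dots,m_\mu$ such that the potentials
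\[
f_0+\sum_{i=1}^{\mu}\varphi_i(\Omega)\,m_i,\qquad\varphi_i\in s\,\C[\![s]\!],
\]
in which the series $\varphi_i$ contributing the first term is a monomial, are normal forms. They are unique up to the graded automorphism group of $B$, which contains the weighted rescalings with finite index.
\end{enumerate}
\end{thm}

Thus \ref{introA} and \ref{introB}(1) provide the sets requested in \cite[Problem 1.1]{BW1} for all $\nu>1$. We do not prove uniqueness for special $f_0$, nor in Types K, L and M. For special $f_0$ the uniqueness problem contains a great deal of commutative singularity theory: if $h$ has order at least four, then $xyz-xzy+h$ is parabolic, and its Jacobi algebra abelianises to the Milnor algebra of the arbitrary function $h^{\rm ab}$.

\begin{cor}[\ref{jet}]
Whether $\Jac(f)$ is noetherian depends only on the $9$-jet of $f$, and $9$ cannot be lowered.
\end{cor}

\subsection{Earlier Work}
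The use of exact potentials and very general coefficients to bound growth is due to Iyudu--Smoktunowicz \cite{ISm} and Iyudu--Shkarin \cite{ISh}; see also \cite[Appendix A]{BW1}. We give a relative version in \S\ref{s:lead}. The case division for $x^3+\cdots$ in \S\ref{s:class} refines that of \cite{Bi}, where the cases with $\Jdim\le1$ already appear.

The leading algebras of Types P and X are those of Artin--Tate--Van den Bergh \cite{ATV}, and the lists \eqref{badP} and \eqref{badX} are due to Mori--Smith \cite{MS} and Mori--Ueyama \cite{MU}. Those of Type J go back to Stephenson \cite{St}. We rederive them in order to locate the exceptions in our coordinates. In Type K the leading algebra is a central extension of the kind studied in \cite{ER}. We are not aware of earlier work on the leading algebras of Types L and M, and we treat them by adapting the method of \cite{ATV} to vector bundles. The homology computation behind \ref{introB}(2) is that of Van den Bergh \cite{VdB1} and Etingof--Ginzburg \cite{EG}.

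\subsection{Notation and Conventions}
We work over $\C$, and $\n=(x_1,\dots,x_d)$. Write $f\cong g$ if $\Jac(f)\cong\Jac(g)$. Automorphisms, cyclic equivalence and nonzero scalars preserve this relation, and the Splitting Lemma reduces everything to $f\in\n^3$ \cite[3.7, 4.5]{BW1}. An algebra $A$ has \emph{exponential growth} if $\sum\dim(A/\J^n)t^n$ has radius of convergence less than one, and \emph{subexponential growth} otherwise. Hilbert series are written $H_M(t)$, and $[n]_t=1+t+\dots+t^{n-1}$. Statements are cited by number alone.

\section{Leading Algebras}\label{s:lead}

This section gives a condition under which higher terms of a potential impose no new leading relations. Some variables are allowed to be nilpotent to leading order.

\begin{setup}\label{setup}
Fix $T\subseteq\{1,\dots,d\}$. In this section $i$ ranges over $T$, $j$ over its complement, and $k,l$ over all indices. Fix integers $c_i\ge2$ and integer weights $w_k$, all positive except that one $w_i$ may be zero, and fix $N$ with $N>(c_i+1)w_i$ for all $i$. Consider
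\[
f=\sum_i\tfrac{1}{c_i+1}x_i^{c_i+1}+g\in\n^2,\qquad g=g_0+(\text{weight}>N),
\]
where $g_0$ is a polynomial of weight $N$. The particular nonzero coefficients in the sum play no role. Set $r_i=[x_i,\partial_ig_0]$ and $r_j=\partial_jg_0$, of weights $N_i=N$ and $N_j=N-w_j$. The \emph{leading algebra} is
\[
B=\C\langle x_1,\dots,x_d\rangle/(x_i^{c_i},\,r_k).
\]
We take $T=\emptyset$ in Types P, X, J. In Types K, L, M the variables indexed by $T$ are $\{x,y\}$, $\{y\}$, $\{x\}$ respectively.
\end{setup}

Let $F^nA$ be the weight filtration on $A=\Jac(f)$, and $G=\gr A$. Since $\partial_if$ has leading term $x_i^{c_i}$, and $[x_i,\partial_if]=[x_i,\partial_ig]$, the algebra $G$ is a quotient of $B$. A variable of weight zero is nilpotent modulo $F^1$, so the filtrations $F^n$ and $\J^n$ agree up to linear changes of index. Either can be used to measure growth.

\subsection{Regularity}
Write $r_l=\sum_kx_kr_{kl}$, $B^{(i)}=B/x_i^{c_i-1}B$ and $B^{(j)}=B$. The identities
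\[
\textstyle\sum_sx_i^sr_ix_i^{c_i-1-s}=[x_i^{c_i},\partial_ig_0]\qquad\text{and}\qquad\sum_k[x_k,\partial_kg_0]=0
\]
give a complex of right modules
\begin{equation}\label{cx}
0\to B(-N)\to\bigoplus_kB^{(k)}(-N_k)\xrightarrow{(r_{kl})}\bigoplus_kB^{(k)}(-w_k)\xrightarrow{(x_k)}B\to\C\to0,
\end{equation}
whose first map has components $1$ at $i$ and $-x_j$ at $j$. The presentation of $B$ shows that it is exact at the last three terms.

\begin{defin}
$B$ is \emph{regular} if it is a free left module over each $\C[x_i]/(x_i^{c_i})$ and \eqref{cx} is exact.
\end{defin}

Given freeness, the kernel of the first map is the socle of $B$. Exactness is then equivalent to $B$ having zero socle and Hilbert series $1/p(t)$, where
\begin{equation}\label{p}
p(t)=1-t^N-\sum_j(t^{w_j}-t^{N-w_j})-\sum_i(t^{w_i}-t^N)\frac{[c_i-1]_{t^{w_i}}}{[c_i]_{t^{w_i}}}.
\end{equation}

\begin{prop}\label{lift}
If $B$ is regular, then $G=B$. If $B$ is also noetherian, then $A$ is a noetherian domain of global dimension three.
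\end{prop}
\begin{proof}
Let $I$ be the Jacobian ideal. The kernel of $(x_k)\colon A^d\to A$ is $I/\n I$. Let $P$ be the free right $A$-module on symbols $\rho_i,\rho_j,\eta_i$ of weights $c_iw_i,N_j,N$. Map it onto $I/\n I$ by $\rho_k\mapsto\partial_kf$ and $\eta_i\mapsto[x_i,\partial_ig]$. The resulting map $\pi\colon P\to A^d$ is filtered, and it kills
\begin{equation}\label{syz}
\rho_ix_i+\eta_i,\qquad\eta_ix_i^{c_i-1}-\rho_i\,\partial_ig,\qquad\textstyle\sum_i\eta_i-\sum_j\rho_jx_j.
\end{equation}
The leading terms of these elements generate the kernel of the corresponding map $\pi_B$ over $B$. Indeed, by exactness of \eqref{cx}, the last two kinds reduce any element of that kernel to the form $\sum\rho_ib_i$. Then $x_i^{c_i-1}b_i=0$, so $b_i\in x_iB$ by freeness.

Let $\mathfrak k=\ker(B\to G)$, suppose that $\mathfrak k_{<n}=0$, and take $\sum x_kb_k\in\mathfrak k_n$. The images of the $b_k$ in $G$ have lifts to $A$ with $\sum x_k\tilde b_k=0$, so $(\tilde b_k)=\pi(z)$ for some $z$. If $z$ has weight less than $n$, its leading term lies in $\ker\pi_B$, and subtracting multiples of \eqref{syz} raises its weight. So we may assume $z\in F^nP$. Then $(b_k)$ lies in the image of $\pi_B$ modulo $\mathfrak k$, and hence $\mathfrak k_n=\sum x_k\mathfrak k_{n-w_k}$. Only a variable of weight zero can contribute, and it is nilpotent. Thus $\mathfrak k_n=0$, and $G=B$ by induction.

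By completeness, the same raising of weights shows that \eqref{syz} generates $\ker\pi$. Eliminating the $\eta_i$ leaves the single generator $\sum\rho_kx_k$. As $A$ has zero socle, we obtain a free resolution $0\to A\to A^d\to A^d\to A\to\C\to0$ whose first map has entries in $\J$. If $B$ is noetherian then so is the complete ring $A$, and its global dimension is therefore three. A noetherian local ring of global dimension three is a domain \cite{Sn}.
\end{proof}

\begin{cor}\label{semi}
Suppose that all weights are positive, and that some $g_0'$ of weight $N$ has regular leading algebra $B'$. Then for every $g$ and $n$, the algebra $A/F^n$ has a quotient of dimension $\dim B'_{<n}$.
\end{cor}
\begin{proof}
Regularity up to a given degree is an open condition on $g_0$: by induction the lower graded pieces form vector bundles, and exactness and freeness are then conditions of maximal rank. So \ref{lift} applies to $(1-s)g+sg_0'$ for very general $s$. The corresponding Jacobian ideals in $\C\langle x_1,\dots,x_d\rangle/F^n$ have a limit at $s=0$ in the Grassmannian. This limit is an ideal containing every $\partial_kf$.
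\end{proof}

\subsection{Chasing Terms}
The following does not require regularity.

\begin{lemma}\label{transversal}
For $n>N$, let $W_n$ be a space of polynomials of weight $n$ that surjects onto $(B/[B,B])_n$. After an automorphism and cyclic equivalence, $f$ has the form in \ref{setup} with $g\in g_0+\prod_{n>N}W_n$.
\end{lemma}
\begin{proof}
The weight $n$ part of $g$ is cyclically equivalent to $w+\sum x_i^{c_i}u_i+\sum r_kv_k$ with $w\in W_n$. Substitute
\[
x_j\mapsto x_j-v_j,\qquad x_i\mapsto\exp(-v_i)(x_i-u_i)\exp(v_i).
\]
Conjugation does not change the cyclic class of a power, and the effect of $u_i$ on $g$ has weight at least $n+N-(c_i+1)w_i>n$. So the substitution replaces the weight $n$ part by $w$ and fixes lower weights. The composites converge as $n\to\infty$.
\end{proof}

When $T=\emptyset$, the equality $G=B$ in \ref{lift}, together with \ref{semi} and \ref{transversal}, holds for quivers with potential. The proofs are the same, with dimensions recorded vertex by vertex.

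\section{Subexponential Growth}\label{s:growth}

This section develops the obstruction that will exclude degenerate principal parts, whatever their higher terms. We begin with the complete local form of an argument of Stephenson--Zhang \cite{SZ}.

\begin{lemma}\label{noeth}
If $A=\Jac(f)$ is left or right noetherian, then it has subexponential growth.
\end{lemma}
\begin{proof}
Set $d_n=\dim A/\J^n$ and suppose that $\sum d_nt^n$ diverges for some $0<t<1$. Choose $l_1,l_2,\dots$ with $\sum t^{l_j}<1$. If $a_j\in\J^{l_j}$ and $a_1A+\dots+a_kA$ had finite codimension $D$, then $d_n\le D+\sum_jd_{n-l_j}$, which would bound the partial sums of $\sum d_nt^n$. So there is always some $a_{k+1}\in\J^{l_{k+1}}$ outside this right ideal, giving an infinite ascending chain. The left case is symmetric.
\end{proof}

\subsection{An Inequality}
Let $Q$ be either one vertex with $d$ loops of positive weights, or the \emph{complete quiver} on $d$ vertices, which has one arrow of weight one for each ordered pair of vertices, loops included. Let $p(t)$ be \eqref{p} with $T=\emptyset$, where in the second case $w_1=\dots=w_d=1$. Then
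\begin{equation}\label{pprime}
p(t)=-t^Np(1/t)\qquad\text{and}\qquad p'(1)=(d-1)N-2\textstyle\sum w_k.
\end{equation}
In particular, if $p'(1)=0$ then $(1-t)^3$ divides $p$.

Let $A$ be the Jacobi algebra of a potential on $Q$ of weight at least $N$. As before $G=\gr A$ is a quotient $B/\mathfrak k$ of the leading algebra. Write $1_i$ for the vertex idempotents, $S_i$ for the simple right modules, $H=H_G$, and $\tau_i$ for the Hilbert series of $S_i\otimes_B\mathfrak k=\Tor^B_1(S_i,G)$.

For a finite dimensional right module $V$ and a left module $M$, over $A$ or $B$, the bimodule complex of the potential \cite[\S5]{Gi} gives a complex $\cC(V,M)$ in homological degrees $3,\dots,0$:
\[
\bigoplus_iV1_i\otimes1_iM(-N)\to\bigoplus_{\alpha\colon j\to i}V1_i\otimes1_jM(w_\alpha-N)\to\bigoplus_{\alpha\colon i\to j}V1_i\otimes1_jM(-w_\alpha)\to\bigoplus_iV1_i\otimes1_iM.
\]
Its $H_0$ and $H_1$ are $\Tor_0(V,M)$ and $\Tor_1(V,M)$, and its $H_3$ is $\Hom(V^*,M)(-N)$. Call a quotient $U$ of the left module $A$ \emph{balanced of size $D$} if $\dim1_iU=D$ for all $i$.

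\begin{prop}\label{ineq}
If $A$ has subexponential growth and has balanced quotients of unbounded size, then
\[
p(t)H(t)\ge(1-t)^2\textstyle\sum_i\tau_i(t)\qquad\text{for }0<t<1.
\]
In particular $p'(1)\le0$.
\end{prop}
\begin{proof}
Let $U$ be balanced of size $D$, with the quotient filtration, and set $u_{i,l}=\dim1_i\gr_lU$. Fix $m$ and put $V=(U/F^{m+1}U)^*$. The complete filtered complex $\cC(V,A)$ has associated graded $\cC(\gr V,G)$. Let $h_0,\dots,h_3$ be the Hilbert series of the homology of the latter. We make three estimates.

First, $(\gr V)^*$ is a quotient of $G$, so $h_3\le H$.

Second, $H_0$ has dimension $\dim V$ for both complexes, and $H_1\cC(V,A)=0$. So in the spectral sequence all of $H_1$ is killed by classes of $H_2$ of strictly smaller weight. Hence $h_2\ge t^{-1}h_1$, and $h_2-h_1\ge(1-t)h_1$.

Third, $\gr V$ is a $G$-module, so $H_1=\gr V\otimes_B\mathfrak k$. Since $\gr V$ surjects onto the semisimple module $(\gr_mU)^*$, we have $h_1\ge t^{-m}\sum_iu_{i,m}\tau_i$.

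Write the Euler characteristic of $\cC(S_i,G)$ as $\chi_i(t)$, so that $\sum_i\chi_i=pH$. The estimates give
\[
\sum_i\sum_{l\le m}u_{i,l}\,t^{-l}\chi_i=h_0-h_1+h_2-h_3\ \ge\ (1-t)\,t^{-m}\sum_iu_{i,m}\tau_i-H.
\]
Multiply by $(1-t)t^m$ and sum over $m\ge0$. The result is $DpH\ge D(1-t)^2\sum\tau_i-H$. Now let $D\to\infty$.
\end{proof}

\subsection{The Critical Case}
Suppose that $A$ is infinite dimensional and of subexponential growth. Consider graded vector spaces $X$, bounded below, for which $H_X(t)/H(t)$ is bounded as $t\to1^-$. Let $\rho(X)$ be the limit of this ratio along a fixed ultrafilter, and let $\cV$ be the quotient category by the Serre subcategory $\rho=0$.

On the abelian category $\cV$, the function $\rho$ is additive, invariant under shifts, and positive on nonzero objects. Thus an injective homogeneous endomorphism, of any degree, is invertible. We suppress shifts, and chase elements as in any abelian category. Call a $B$-module $X$ in $\cV$ \emph{exact} if every $\cC(S_i,X)$ is acyclic in $\cV$.

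\begin{prop}\label{crit}
Suppose that $A$ has subexponential growth, that $p'(1)=0$, and that $A/F^n$ has balanced quotients whose size grows faster than linearly in $n$. Then $G$ is a nonzero exact module in $\cV$. Furthermore, every submodule $\Psi\subseteq G$ in $\cV$ with $B_{>0}\Psi=\Psi$ is exact.
\end{prop}
\begin{proof}
We have $\rho(G)=1$, and $\tau_i/H\to0$ by \ref{ineq}. So $H_0$ and $H_1$ of $\cC(S_i,G)$ vanish in $\cV$. Let $X=G/\Psi$, where $\Psi=0$ is allowed. It suffices to show that $X$ is exact.

As $H_0\cC(S_i,\Psi)=0$, both $H_0$ and $H_1$ of $\cC(S_i,X)$ vanish. By d\'evissage the same holds for $\cC(V,X)$, for any finite dimensional graded $V$. Consequently $H_2\cC(-,X)$ preserves surjections. Also $\rho(H_2)=\rho(H_3)$, because $Q$ is symmetric and so the alternating sum of $\rho$ over the terms is zero. Taking $V=(G/G_{>m})^*$ gives
\[
\dim(1_iG_m)\cdot\rho\big(H_2\cC(S_i,X)\big)\le\rho\big(H_3\cC(V,X)\big)\le\rho(X)\le1.
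\]
The numbers $\dim1_iG_m$ are unbounded, so $H_2$ and hence $H_3$ of $\cC(S_i,X)$ vanish.
\end{proof}

\section{The Six Families}\label{s:six}

This section proves the following.

\begin{thm}\label{six}
For every principal part in Table~\ref{tab}, the leading algebra is regular and noetherian, and $\dim B_{<n}$ grows as $n^3$.
\end{thm}

In Types P and X this is known. Outside \eqref{badP} and \eqref{badX} the algebra $B$ is $3$-Calabi--Yau and Artin--Schelter regular, with resolution \eqref{cx}, by \cite[Table 1 and \S1.7]{MS} and \cite[\S3]{MU}. It is then noetherian by \cite{ATV}. In all types, the growth statement follows from regularity and \eqref{p}.

\subsection{Stars and Type K}
Set $B_{pqr}=\C\langle x,y\rangle/(x^p,y^q,[x,(x+y)^r])$. This is the algebra $B$ attached to $g_0=(x+y)^{r+1}$ when both variables lie in $T$ and have weight one. The element $\zeta=(x+y)^r$ is central.

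\begin{prop}\label{star}
Let $\chi=\frac1p+\frac1q+\frac1r-1$. If $\chi>0$ then $B_{pqr}$ is finite over $\C[\zeta]$. If $\chi=0$ it is regular and noetherian. If $\chi<0$ it is regular and grows exponentially.
\end{prop}
\begin{proof}
The algebras $\bar B=B/(\zeta)$ and $B/(\zeta-1)$ are the corners, at the central vertex, of the preprojective algebra and of a deformed preprojective algebra of the star $T_{p,q,r}$ \cite{MOV,Me}. We use the following known facts \cite{CBH,MOV,EE}. The algebra $\bar B$ is finite dimensional if $\chi>0$, and noetherian if $\chi=0$. If $\chi\le0$ then $\gr B/(\zeta-1)=\bar B$, the preprojective algebra being Koszul of global dimension two, and
\[
H_{\bar B}^{-1}=1+t-t\sum_{n=p,q,r}[n-1]_t/[n]_t.
\]
The case $\chi>0$ follows, so let $\chi\le0$. Then $\zeta$ is a nonzerodivisor, so $B$ has zero socle and $H_B=H_{\bar B}/(1-t^r)$. This is the series required by \eqref{p}. The displayed function has value $\chi$ at $t=1$, so $H_B$ has a pole in $(0,1)$ when $\chi<0$. When $\chi=0$, $B$ is noetherian because $\bar B$ is.

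It remains to prove freeness, which may be checked on $\bar B$. With $z=x+y$ there is an exact sequence
\[
\bar B(-1)\to\big(\bar B/x^{p-1}\bar B\oplus\bar B/y^{q-1}\bar B\oplus\bar B/z^{r-1}\bar B\big)(-1)\to\bar B\to\C\to0.
\]
Decomposing into Jordan blocks shows that $H_{\bar B/x^{p-1}\bar B}\ge H_{\bar B}[p-1]_t/[p]_t$ for small $t>0$, with equality only if $\bar B$ is free over $\C[x]/(x^p)$. The same holds for $y$ and $z$. The exact sequence and the formula for $H_{\bar B}$ force equality in all three.
\end{proof}

Modulo $x^2$, $y^4$ and commutators, $(x+y)^5$ equals $5xyxy^2$. So the leading algebra of Type K is $B_{244}$. It is bigraded, and regularity does not depend on the choice of weights. This proves \ref{six} in Type K.

\subsection{A Criterion on Curves}
In Type J set $c=1$ and $C=\C$. For a left $B$-module $M$, let $\cK(M)=\cC(\C,M)$.

In Types L and M write $e$ for the variable of weight zero and $u$ for the other, so that $(c,N)=(3,3)$ or $(2,4)$. Set $C=\C[e]/(e^c)$ and $r=\partial_ug_0=\sum e^tur_t$. Since $[e,\partial_eg_0]=-[u,r]$, we have $B=(C*\C[u])/(r)$, and $\sum_se^s[u,r]e^{c-1-s}=0$ in $C*\C[u]$. This gives a $C$-linear complex
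\[
\cK(M)=\big(M(-N)\to C\otimes M(1-N)\to C\otimes M(-1)\to M\big)
\]
with maps $m\mapsto\sum e^s\otimes ue^{c-1-s}m$, \ $1\otimes m\mapsto\sum e^t\otimes r_tm$ \ and \ $1\otimes m\mapsto um$.

In all three types, $H_i\cK(M)=\Tor_i^B(C,M)$ for $i\le1$, and $H_3\cK(M)$ is the annihilator of $B_{>0}$ in $M(-N)$. By cyclic symmetry, the dual of $\cK$ is its right-handed analogue.

Let $E$ be a connected reduced projective curve with trivial dualising sheaf, and $\sigma$ an automorphism. Let $\cL=\cO(o)$ for a smooth point $o$ whose orbit meets every component. Define $\cL_n$ for $n\in\Z$ by $\cL_0=\cO$ and $\cL_{n+1}=\cL_n\otimes\sigma^{n*}\cL$. Let $\cF\cong\sigma^*\cF$ be an iterated extension of $c$ copies of $\cO$, with $\End\cF=C$. Put
\[
\cM_n=\mathcal End(\cF)\otimes\cL_n,\qquad S=\textstyle\bigoplus_nH^0(\cM_n),\qquad s\cdot s'=s\,\sigma^{n*}(s')\ \text{ for }s\in S_n.
\]
The ring $S$ acts $\cO$-linearly on the left of $\cM=\bigoplus_n(\sigma^{-n})^*\cM_n$.

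\begin{prop}\label{curve}
Suppose that $B\to S$ is a graded homomorphism such that
\begin{enumerate}
\item it is surjective in degrees less than $N$;
\item in the complex of vector bundles $\C\otimes_C\cK(\cM)$, the first map is injective on fibres, the last is surjective, and the complex is exact at the generic points of $E$.
\end{enumerate}
Then $B$ is regular and noetherian.
\end{prop}
\begin{proof}
By (2), each graded piece of $\C\otimes_C\cK(\cM)$ has homology only in degree one, and this has finite length. Since $\chi(\cM_n)=c^2n$ is linear in $n$ and $(1-t)^3$ divides $p$, the length is zero. The terms of $\cK(\cM)$ are $C$-flat, so $\cK(\cM)$ is acyclic.

Set $S'=\bigoplus H^1(\cM_n)$. Then $S$ lies in degrees $\ge0$, and $S'$ is its graded dual by Serre duality. Hypercohomology gives $H_i\cK(S)\cong H_{i+2}\cK(S')$. For $i=0$ this shows that $S/B_{>0}S$ lies in degrees less than $N$, so $B\to S$ is surjective by (1). The annihilator of $B_{>0}$ in $S'$ is therefore $S'_0\cong C$. Thus $H_1\cK(S)\cong C(-N)$, whilst $H_2\cK(S)=0$.

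For $I=\ker(B\to S)$, the long exact sequence now gives $C\otimes_BI\cong C(-N)$ and $\Tor^B_1(C,I)=0$. So $I$ is a free left module on one element $\Omega$ of degree $N$. The dual complex shows that it is also a free right module on one element $\Omega'$ of degree $N$. These generators differ by a unit of the local ring $C$, so $\Omega$ is a normal nonzerodivisor.

Hence $B$ has zero socle, it is $C$-free because $S$ is, and
\[
H_B=\frac{1}{1-t^N}\Big(c+\frac{c^2t}{(1-t)^2}\Big)=\frac1{p(t)}.
\]
Finally, $\cL$ is $\sigma$-ample. By \cite{AV} the subring $\bigoplus H^0(\cL_n)$ is noetherian, and $S$ is finite over it on both sides. So $S$ is noetherian, and then so is $B$ by \cite[8.2]{ATV}.
\end{proof}

One line of parameters in each type will be reached by twisting.

\begin{lemma}\label{twist}
Let $g_0$ be a combination, with nonzero coefficients, of one of the triples
\[
\text{\textup{J}: }y^6,(xy)^2,x^3;\qquad\text{\textup{L}: }x^3,a^3,b^3;\qquad\text{\textup{M}: }y^4,b^2,a^4.
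\]
If $B$ is regular and noetherian for one choice of coefficients, then it is so for all choices.
\end{lemma}
\begin{proof}
Let $\xi$ be a primitive $N$th root of unity and $\Gamma=\Z[\xi]\rtimes\Z$, with $(v,m)(v',m')=(v+\xi^mv',m+m')$. In Type J give $y,x$ degrees $(0,1),(1,2)$. Otherwise give $u,e$ degrees $(0,1),(1,0)$. All three words have the central degree $(0,N)$, so $B$ is $\Gamma$-graded.

Each word traces a closed polygon in $\C$. The three signed areas are proportional to $(0,0,1)$, $(0,1,4)$ and $(0,0,1)$ in the respective types. Twisting the product by the cocycle $\exp(\lambda\operatorname{Im}(\bar v\xi^mv'))$ multiplies each coefficient of $g_0$ by the exponential of a fixed multiple of $\lambda$ times the area. The area is not an affine function of the number of $x$'s and $y$'s, so twisting and rescaling reach all nonzero coefficients.

Twisting preserves the Hilbert series, the socle, $C$-freeness and the $\Gamma$-homogeneous one-sided ideals. Order the group $\Z[\xi]$, and take leading terms with respect to $v$ for right ideals, or $\xi^{-m}v$ for left ideals. This turns a graded one-sided ideal into a $\Gamma$-homogeneous one with the same Hilbert series, so the noetherian property is preserved too.
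\end{proof}

\subsection{Type J}
The relations are
\[
x^2=\beta yxy+\gamma y^4,\qquad\beta xyx+\gamma(xy^3+yxy^2+y^2xy+y^3x)+\delta y^5=0.
\]
If $\gamma=0$ we may assume that $\delta=-\beta^3$, by \ref{twist}. So in every case $\delta=\kappa\gamma-\beta^3$ for some $\kappa$. Let $E$ be the plane cubic with affine equation
\[
(v+\beta)u^2+(v^2+\kappa v+\gamma+\beta^2)u+(v+\beta)(\beta v+\gamma)=0.
\]
It is symmetric in $u$ and $v$. It meets the line at infinity transversally at $o_1=(1:0:0)$, $o_2=(1:-1:0)$ and $o_3=(0:1:0)$, and so is reduced.

The involution $\iota\colon u\mapsto(\beta v+\gamma)/u$ preserves the equation up to a factor. The curve has a singular point on $u=0$, or contains the line $\beta v+\gamma=0$, only if $\gamma=\beta^2$ and $\kappa=3\beta$. This is the excluded case $(\gamma,\delta)=(\beta^2,2\beta^3)$. So $\iota$ is a birational involution of $E$ that is defined at all singular points, and hence is an automorphism. Composing with the symmetry gives the Lyness map
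\[
\sigma(u,v)=\big(v,(\beta v+\gamma)/u\big).
\]
The polar divisors of $u$ and $v$ are $o_1+o_2$ and $o_2+o_3$. Since $\iota$ fixes $v$ and $\iota^*u$ is finite at $o_2$, it exchanges $o_2$ and $o_3$. Thus $\sigma(o_3)=o_2$ and $\sigma(o_2)=o_1$. Put $o_n=\sigma^{1-n}(o_1)$ and $u_n=\sigma^{(n-1)*}u$, which has polar divisor $o_n+o_{n+1}$.

Take $\cL=\cO(o_1)$ and $\cF=\cO$, and send $y\mapsto1\in S_1$ and $x\mapsto u\in S_2$. The relations become
\[
u_1u_3=\beta u_2+\gamma,\qquad\beta u_1u_4+\gamma(u_1+u_2+u_3+u_4)+\delta=0.
\]
The first defines $\sigma$. After lowering indices by one, the second is $\gamma/uv$ times the equation of $E$.

Now $u_3$ vanishes at $o_1$, so $o_1,\dots,o_4$ are distinct. By their poles, $1,u_1,\dots,u_{n-1}$ form a basis of $S_n$ for $1\le n\le5$, except that if $o_5=o_1$ we replace $u_4$ by $u_1u_4$. This is \ref{curve}(1). For \ref{curve}(2), the section $x$ is nonzero at both $o_1$ and $o_2$, so the two entries of each outer map have no common zero. The middle map has the entry $x$, which is generically nonzero. This proves \ref{six} in Type J.

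\subsection{Types L and M}
Encode the word $e^{k_0}ue^{k_1}u\cdots ue^{k_n}$ as $e_0^{k_0}\cdots e_n^{k_n}\in C^{\otimes(n+1)}$. Up to a scalar, the relation $r$ becomes
\begin{align*}
\text{L:}\quad\Phi&=1+\sum_{i,j,k\in\{1,2\}}m_{i+j+k}\,\frac{e_0^ie_1^je_2^k}{i!\,j!\,k!},\\
\text{M:}\quad\Phi&=1+\beta(e_0e_2+e_1e_3)+\gamma\sum_{i<j<k}e_ie_je_k+\delta e_0e_1e_2e_3.
\end{align*}
In Type M we have multiplied $\beta,\gamma,\delta$ by nonzero constants. In Type L the cubic form is $m_3a^3+3m_4a^2b'+3m_5ab'^2+m_6b'^3$, with $b'=b/2$ and $m_3=1$. The automorphisms $e\mapsto e+\lambda e^2$ of $C$ add multiples of $b$ to $a$. So $B$ depends only on
\[
I_1=m_5-m_4^2\qquad\text{and}\qquad I_2=m_6-3m_4m_5+2m_4^3,
\]
and the form is a cube exactly when $I_1=I_2=0$.

\subsubsection*{The curves}
Let $E$ be a Weierstrass cubic, possibly singular, whose smooth locus is $\C/\Lambda$ with coordinate $z$. Let $\theta$ be its sigma function and $\ell=\log\theta$, so that $\ell''=-\wp$. If $\sum a_i=\sum b_i$, then $\prod\theta(z-a_i)/\theta(z-b_i)$ is a rational function on $E$, invertible at any singular point. For singular $E$, the function $\theta$ is a Gaussian multiple of $\theta_0=\sin(kz)/k$ or $\theta_0=z$.

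In Type M we also use the \emph{double} of a singular cubic. It consists of two copies of the normalisation. In the nodal case each end of one copy is glued to the opposite end of the other. In the cuspidal case they are tangent at infinity, with $1/z$ on one matched to $-1/z$ on the other. The smooth locus is the group $\C/\Lambda\times\Z/2$, its translations extend to the curve, and $dz$ trivialises the dualising sheaf. Here we put $\theta=\theta_0$ on the identity component and $\theta=1$ on the other.

Fix a smooth point $\eta$, with a chosen lift, such that $0,\eta,\dots,(N-2)\eta$ are distinct. On a double, take $\eta$ in the non-identity component. Let $\sigma$ be translation by $\eta$ and let $o=0$.

Let $\cP=\cO([e]-[0])$ on $E\times\operatorname{Spec}C$, and regard its sections as rational multiples of $\theta(z-e)/\theta(z)$. The functions
\[
\frac{\theta(z+\eta-e)\,\theta(z)}{\theta(z+\eta)\,\theta(z-e)}\qquad\text{and}\qquad\frac{\theta(z-e+e')\,\theta(z-e')}{\theta(z)\,\theta(z-e)}
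\]
are rational and invertible at singular points. On a double this is seen by expanding at the ends. The first identifies $\sigma^*\cP$ with $\cP$. The second shows that $\theta(z-e+e')$ is a section of $\cL\otimes\cP_e\otimes\cP_{e'}^{-1}$, and it generates all sections over $C\otimes C$.

Let $\cF$ be the pushforward of $\cP$ to $E$, which is the Atiyah bundle of rank $c$. Write operators on $\cF$ as kernels $X(z;e,e')$, acting by
\[
\varphi\mapsto\Res_{e'=0}X(z;e,e')\,\varphi(e')\,\theta(e')^{-c}\,de'.
\]
The endomorphisms of $\cF$ are the multiples of $\theta(z-e+e')/\theta(z)$ by elements that annihilate $e-e'$, so $\End\cF=C$. We will send $u$ to the kernel $\upsilon(e,e')\,\theta(z-e+e')\in S_1$, for a suitable unit $\upsilon\in C\otimes C$.

\begin{lemma}\label{res}
Set $R=\theta(\eta+e_0+e_1+e_2)$ in Type \textup{L}. In Type \textup{M} set $q=2\eta+e_0+e_2+e_3$ and
\[
R=\frac{\theta(\eta-e_1+e_3)\,\theta(q)^2}{\theta(q-e_1)\,\theta(\eta+e_0+e_2)}.
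\]
Then the iterated residue at $e_1=\dots=e_{N-2}=0$ of
\[
R\cdot\prod_{j=0}^{N-2}\theta(z+j\eta-e_j+e_{j+1})\cdot\prod_{j=1}^{N-2}\theta(e_j)^{-c}
\]
is zero.
\end{lemma}
\begin{proof}
In Type L the three zeros in $e_1$ sum to $0$. So the expression is a rational function of $e_1$ on $E$ with a single pole, and its residue vanishes.

In Type M the zeros in $e_1$ sum to $q$, and the poles are $0,0,q$. So the residues at $0$ and $q$ sum to zero. This also holds on a double: as a function of $e_1$ on the identity component, the expression then has one factor $\theta_0$ above and three below, so it is periodic and decays at the ends. Up to sign, the residue at $q$ is
\[
\theta(z-\eta-e_0-e_3)\,\theta(z+2\eta+e_3+e_2)\,\theta(z+2\eta+e_3-e_2)\,\theta(e_2)^{-2}.
\]
This is even in $e_2$, and so has no residue at $e_2=0$.
\end{proof}

\subsubsection*{The parameters}
By \ref{res}, the relation $\Phi$ holds in $S$ provided that $\Phi\cdot\prod\upsilon(e_j,e_{j+1})$ equals $R$ times a unit in $e_0,e_{N-1}$.

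In Type L, the terms of $\log R$ that omit a variable can be absorbed in this way, by symmetry. Exponentiating the rest gives $\Phi$, with
\[
(m_3,m_4,m_5,m_6)=\big(\ell^{(3)},\ \ell^{(4)},\ \ell^{(5)},\ \ell^{(6)}+4(\ell^{(3)})^2\big)(\eta).
\]
For any $X,Z\in\C$ there is a cubic with a smooth point $\eta$ at which $(\wp,\wp',\wp'')=(X,-1,Z)$. Since $\wp'''=12\wp\wp'$, this gives $(1,-Z,12X,-8-12XZ)$, and so
\[
I_1=12X-Z^2,\qquad I_2=2ZI_1-8.
\]
We obtain every $(I_1,I_2)$ with $I_1\ne0$, and the point $(0,-8)$. By \ref{twist}, these suffice.

In Type M, the coefficients of $e_0e_1$, $e_1e_2$ and $e_2e_3$ in $\log R$ all equal $\ell''(2\eta)$. Those of $e_1$ and $e_2$ both equal $\ell'(2\eta)-\ell'(\eta)$. So these terms can be absorbed, and the rest give $\Phi$ with
\[
\beta=\ell''(2\eta)-\ell''(\eta),\qquad\gamma=-\wp'(2\eta),\qquad\delta=\beta^2-\wp''(2\eta).
\]
Given $(\beta,\gamma,\delta)$ with $\gamma\neq0$, set $Y=-\gamma$ and $Z=\beta^2-\delta$. Solve $Z+mY=2\beta^2$ for $m$, and put $X=(m^2-8\beta)/12$. In the coordinate $s=\wp-X$, consider the Weierstrass cubic
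\[
w^2=4s^3+12Xs^2+2Zs+Y^2=(ms-Y)^2+4s(s-\beta)^2.
\]
At the smooth point $Q=(0,Y)$ we have $(\wp',\wp'')=(Y,Z)$. The line $w=ms-Y$ meets the cubic at $-Q$, and twice at a point with $s=\beta$.

If that point is smooth, call it $\eta$. Then $2\eta=Q$ and $\wp(\eta)-\wp(2\eta)=\beta$. If it is singular, pass to the double, and choose $\eta$ in the non-identity component with $2\eta=Q$. Then $\ell''(\eta)=0$, and $\ell''=\beta-s$ on the identity component. Either way the given parameters are realised.

The same construction with $Y=0$ and general $m$ realises $(1,0,-1)$. By \ref{twist} this suffices for $\gamma=0$.

\subsubsection*{The hypotheses of \ref{curve}}
For (1), by Nakayama's Lemma we may put $e_0=e_n=0$, which reduces $S_n$ to $H^0(\cL_n)$. Taking Taylor coefficients in the inner variables, the image of $B_n$ contains the products of $\prod_{j<n}\theta(z+j\eta)$ with $1$ and with
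\[
v_j=\ell'(z+(j-1)\eta)-\ell'(z+j\eta),\qquad1\le j<n.
\]
For $n<N$ these $n$ sections are independent, by their poles, and so they span.

For (2), up to tensoring with $\cF^\vee$ and line bundles, the complex is
\[
\cF/e\cF\to\cF\to\cF\to\cF/e\cF.
\]
Up to units and translation, the outer maps have kernels $\theta(z-e)$ and $\theta(z+e')$. These are nonzero elements of $C$ at every point, since $\theta$ has simple zeros and $c\ge2$.

It remains to show that the middle map has generic rank at least $c-1$. In Type L its kernel is $\theta(\eta+e+e')\theta(z-e+e')$, up to units in one variable. The mixed second derivative of its logarithm is $\ell''(\eta)-\ell''(z)\not\equiv0$, so the rank is at least two. In Type M, its kernel at $e=e'=0$ is a nonzero multiple of $\theta(z)\theta(z+\eta)(v_1+\text{constant})$, which vanishes on no component.

This completes the proof of \ref{six}.\qed

\section{Degenerate Principal Parts}\label{s:deg}

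This section shows that no choice of higher terms can repair a failure of the conditions in Table~\ref{tab}.

\subsection{Positive Weights}

\begin{prop}\label{deg1}
$A=\Jac(f)$ has exponential growth in each of the following cases.
\begin{enumerate}
\item $d\ge4$ and $f\in\n^3$.
\item $d=3$ and $f\in\n^3$ has cubic part in \eqref{badP}, or $d=2$ and $f\in\n^4$ has quartic part in \eqref{badX}.
\item $f$ has the shape of Type \textup{J}, but the conditions fail.
\item $f\in x^3+y^5+\n^6$ or $f\in x^3+y^4+\n^8$, with $d=2$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (4) follows from \ref{semi} and \ref{star}, using $B_{245}$ and $B_{237}$.

In the other cases suppose that growth is subexponential. The algebra is infinite dimensional in (1) by \cite[4.7]{BW1}. It has at least cubic growth in (2) and (3), by \ref{semi} and \ref{six}.

In (1), unit weights give $p'(1)>0$, contradicting \ref{ineq}. For $n\gg0$, so do the following weights in (2):
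\[
\begin{array}{lll}
\text{cubics not involving }z&(n,n,n-1)&N=3n\\
x^2y+z^3&(n+1,n-2,n)&N=3n\\
xz^2+y^2z&(n-4,n-1,n+2)&N=3n\\
\text{quartics }0,\ x^4,\ x^3y&(n+1,n-1)&N=4n+2.
\end{array}
\]
For the forms containing $xyz$ or $(xy)^2$, use weights $(n+1,n+1,n-2)$ or $(n+1,n-1)$, so that this word alone is $g_0$. In every remaining case $p'(1)=0$. So by \ref{crit} the complex
\[
0\to G\xrightarrow{(x_k)}G^d\xrightarrow{\ \mathsf d\ }G^d\xrightarrow{(x_k)}G\to0,\qquad\mathsf d=(r_{kl}),
\]
is exact in $\cV$, and the image of $\mathsf d$ has $\rho=d-1$. Moreover, a submodule $\Psi=B_{>0}\Psi$ on which $\mathsf d$ vanishes must be zero.

\emph{Sums of powers.} If $x^c=0$ then $\rho(x^{c-1}G)\le1/c$. For $x^3+y^3+z^3$, for $x^4+y^4$, and for Type J with $\beta=\gamma=0$, the map $\mathsf d$ is diagonal. Its image has $\rho$ at most $\frac32$, $\frac23$ and $\frac7{10}$ respectively, which is too small.

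\emph{The form $xyz$.} The image has $\rho=\rho(xG)+\rho(yG)+\rho(zG)$. Since $xy=yz=zx=0$, any two summands total at most $1$. So the sum is at most $\frac32$.

\emph{The form $(xy)^2$.} Here $\mathsf d(m,m')=(yxm',xym)$, up to a scalar. Let $\Psi=\ker y$. Exactness at $(m,0)$ gives $\Psi\subseteq x\Psi$, and equality follows by comparing $\rho$. So $\Psi$ is a submodule with $B_{>0}\Psi=\Psi$ on which $\mathsf d$ vanishes, and hence $\Psi=0$. By symmetry $x$ is also injective, contradicting $xyx=0$.

\emph{Type J at $(\beta,\gamma,\delta)=(1,0,0)$.} Here $\mathsf d(m,m')=(xm-yxm',-xym)$. For $\Psi=\ker x$, exactness at $(0,m')$ gives $\Psi=y\Psi$. As before $\Psi=0$, contradicting $x^3=0$.

\emph{Type J at $(1,1,2)$.} Put $v=x+y^2$ and $\omega=xy+yv=yx+vy$. Then
\[
\mathsf d(m,m')=(xm-yvm',\,-vym-v^2m'),\qquad\omega v=0,\qquad xv=\omega y.
\]
Let $vm=0$. Then $\mathsf d(0,m)=0$, so $m=ym_1$ with $xm_1=0$. Then $\mathsf d(m_1,0)=0$, so $m_1=xm_2$ with $ym_2=0$. Then $(0,m_2)$ lies in the image of $\mathsf d$, so $m_2\in vG$. Hence $m=yxm_2=\omega m_2=0$. Thus $v$ is invertible, which forces $\omega=0$ and $x=0$. But then $y^2=v$ is invertible and $y^3=\omega=0$, which is absurd.

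Up to rescaling $y$, these are all the cases.
\end{proof}

\subsection{Weight Zero}
The two remaining cases are handled by separating the eigenvalues of the nilpotent variable.

\begin{lemma}\label{split}
Let $f=e^{c+1}/(c+1)+g(e,u)$ be as in \ref{setup}, with weights $(0,1)$ and $(c,N)=(3,3)$ or $(2,4)$, and with $g$ polynomial in each weight. Suppose that $\Jac(f)$ has subexponential growth. Let $\lambda\in\C^c$ be very general on an irreducible curve through $0$, and assume that its coordinates are distinct.

Then on the complete quiver with $c$ vertices there is a potential that satisfies the hypotheses of \ref{crit}, and whose leading form is $g_0$ evaluated at $e=\sum\lambda_i1_i$ and $u=\sum\alpha$, the sum of all arrows.
\end{lemma}
\begin{proof}
Replace $e^{c+1}/(c+1)$ by a primitive of $\prod(e-\lambda_i)$ to obtain $f_\lambda$. The algebras
\[
A_{\lambda,n}=\C\langle e,u\rangle/\big((\partial_ef_\lambda,\partial_uf_\lambda)+(u)^n\big)
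\]
are the fibres of a finite $\C[\lambda]$-module, and $A_{0,n}=\Jac(f)/F^n$. By semicontinuity, $\dim A_{\lambda,n}\le\dim A_{0,n}$ for all $n$.

Add a loop $z_i$ at each vertex, and substitute $e=\sum(\lambda_i1_i+z_i)$ and $u=\sum\alpha$ into $f_\lambda$. Let $A'$ be the Jacobi algebra of the resulting potential. Its relations are $\partial_uf_\lambda$ and the diagonal blocks of $\partial_ef_\lambda$. The other blocks vanish too, since $[e,\partial_ef_\lambda]=-[u,\partial_uf_\lambda]$ and the $\lambda_i$ are distinct. In $A'/(u)^n$ the $z_i$ are nilpotent and the $1_i$ are polynomials in $e$. So $A'/(u)^n$ is a quotient of $A_{\lambda,n}$, and $A'$ has subexponential growth.

Each $z_i^2$ occurs in the potential with nonzero coefficient. Give $z_i$ weight $N$ and the other arrows weight $2$. Then \ref{transversal} removes all other occurrences of the $z_i$ without changing the leading form. So $A'$ is the Jacobi algebra of a potential of the stated kind.

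It remains to find balanced quotients. Let $\Z/c$ act on the Artin--Schelter regular algebra with potential $x[y,z]$ if $c=3$, or $[x,y]^2$ if $c=2$, so that the generators span the regular representation. The potential is invariant. The skew group algebra is therefore a regular Jacobi algebra on the complete quiver \cite{BSW}, and it has the same cubic growth function at every vertex. Now apply \ref{semi}.
\end{proof}

\begin{prop}\label{deg2}
Let $f=x^3+y^4+h(a,b)$. Then $\Jac(f)$ has exponential growth if
\begin{enumerate}
\item $h=\beta b^2+(\text{degree}\ge5\text{ in }y)$ with $\beta\ne0$, or
\item $h=\beta(a+\nu b)^3+(\text{degree}\ge4\text{ in }x)$ with $\beta\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose not. Rescale, and apply \ref{split} and \ref{crit} to obtain a nonzero exact module $G=\bigoplus G_\lambda$ in $\cV$, where the subscript now labels the vertex.

(1) Let $x$ have eigenvalues $\lambda=0,\ep$. The relation is $y^3+yw+wy=0$, where $w=xy^2x$. The exact complexes are
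\[
0\to G_\lambda\xrightarrow{\,y\,}G\xrightarrow{\,y^2+w+\lambda yxy\,}G\xrightarrow{\,1_\lambda y\,}G_\lambda\to0.
\]
We first show that $y$ is nilpotent. Commuting the relation with $y$ gives $y^2w=wy^2$. This element is fixed by $1_\ep$ on both sides, so it equals $\kappa w^2$ with $\kappa=\ep^{-2}$. Multiplying the relation by $w$ on either side gives
\[
(\kappa+1)yw^2=-wyw=(\kappa+1)w^2y.
\]
So $y$ commutes with $w^2$. Multiplying by $w$ again gives $(\kappa+1)yw^3=-w^3y$ and $(\kappa+1)w^3y=-yw^3$. As $\ep$ is very general, both vanish. Thus $y^7=-\kappa^2(yw^3+w^3y)=0$.

Hence $K=\ker y$ is nonzero. For $k\in K$ the relation gives $ywk=0$. Since $wk\in G_\ep$, on which $y$ is injective, $wk=0$. So both middle maps kill $k$, and $k=y\psi_0=y\psi_\ep$ for unique $\psi_\lambda\in G_\lambda$.

Let $\Psi_\lambda\cong K$ consist of these elements, and put $\Psi=\Psi_0\oplus\Psi_\ep$. The map $k\mapsto\psi_0-\psi_\ep$ is an injective endomorphism of $K$, so $K\subseteq\Psi$ and $1_\lambda K=\Psi_\lambda$. Thus $\Psi$ is a submodule with $B_{>0}\Psi=\Psi$, and it is exact by \ref{crit}. But $y^2\Psi=0$, so the middle map for $\lambda=0$ vanishes on $\Psi$. Exactness gives $2\rho(K)=\rho(\Psi)=\rho(\Psi_0)=\rho(K)$, a contradiction.

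(2) Choose the curve in \ref{split} so that $s=y+\nu y^2$ has eigenvalues $0,\ep,-\ep$, and label the vertices by these. The relation is $x^2+sxsxs=0$. With $z=sxs$, the exact complexes are
\[
0\to G_\lambda\xrightarrow{\,x\,}G\xrightarrow{\,x+\lambda z\,}G\xrightarrow{\,1_\lambda x\,}G_\lambda\to0.
\]
Let $K=\ker x\cap\ker z$. For each $\lambda$, every $k\in K$ is $x\psi_\lambda$ for a unique $\psi_\lambda\in G_\lambda$. Define $\Psi=\bigoplus\Psi_\lambda$ as before. The element $\psi_\ep+\psi_{-\ep}-2\psi_0$ is killed by $x$ and by $xs$, so it gives an injective endomorphism of $K$. As in (1), $\Psi$ is an exact submodule. On $\Psi$, the kernel of $x$ has $\rho=2\rho(K)$, whilst exactness for $\lambda=0$ makes it $\rho(K)$. Hence $K=0$.

It follows that $xG_\ep\cap xG_{-\ep}=0$, so $x$ is injective on $G'=G_\ep\oplus G_{-\ep}$. By the relation, $V=x^2G$ lies in $G'$, and therefore $xV=V$. The element $x^3=-(xs)^3=-(sx)^3$ is central, so $V=x^3G$ is a submodule.

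On $V$, the automorphisms $x$ and $t=s/\ep$ satisfy $t^2=1$ and $(xt)^3=-\ep^{-3}x^3$. Modulo the central subgroup generated by $x^3$ and $-\ep^3$, they generate a quotient of the tetrahedral group, which has order $12$. By transfer, the twelfth power map is a homomorphism on the group they generate. Thus $\ep^{-12}x^{12}=(xt)^{12}=x^{12}$. As $\ep$ is very general, $V=0$.

So $x^2=0$ on $G$. For $\lambda\ne0$, the identity $(x+\lambda z)xG_\lambda=0$ now gives $xG_\lambda\subseteq K=0$, and so $G'=0$. Then $x$ is injective on $G=G_0$ and has square zero, a contradiction.
\end{proof}

\section{The Classification}\label{s:class}

We first treat the ADE potentials. The bound on their growth is in \cite{BW1,Bi}. The following short argument also gives the noetherian property.

\begin{lemma}\label{ade}
$\Jac(f)$ is noetherian with $\Jdim\le1$ if $d\le1$, and in each of the following cases with $d=2$.
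\begin{enumerate}
\item $f\in\n^3$, and its cubic part is neither zero nor a cube.
\item $f=x^3+xy^3+(\text{weight}>9)$, for weights $(3,2)$.
\item $f=x^3+y^5+(xy)^2+(\text{weight}>6)$, for weights $(2,1)$.
\item $f=x^3+y^4+h(a,b)$, where $h$ has order at least two in $a,b$ and contains $a^2$, or $ab$, or both $b^2$ and $a^3$, as cyclic words.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to find a leading algebra that is finite over $\C[\zeta]$ for a homogeneous central element $\zeta$. This is clear if $d\le1$.

(1) The cubic part may be taken to be $xy^2$ or $xy^2+x^3$. Take $\zeta=x^2$.

(2) Again $\zeta=x^2$ is central, and the quotient has dimension twelve \cite[7.8]{BW1}.

(3) Put $y$ in $T$. After rescaling, the relations include $y^4=0$ and $x^2=yxy$. Then $z=x^3=xyxy=yxyx$ is central, $y$ commutes with $xyx$, and so $z^4=0$. The element
\[
\zeta=xyx+xy^3+yxy^2+y^2xy+y^3x
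\]
commutes with $y$. It also commutes with $x$, since the commutator of $x$ with the last four terms is $xyx^2-x^2yx$. The algebra is spanned by words avoiding $x^2$ and $y^4$. Any sufficiently long such word contains one of
\[
xyxy=z,\qquad yxy^2xy=xz,\qquad y^3xy^3=\zeta y^3-zy^2.
\]
So $B/(z,\zeta)$ is finite dimensional, which suffices as $z$ is nilpotent.

(4) Put both variables in $T$. Use weights $(4,3)$ if $a^2$ or $ab$ occurs, and weights $(1,1)$ otherwise. Modulo $x^2$, $y^3$ and commutators, the powers $(x+y)^4$, $(x+y)^5$, $(x+y)^6$ are $2a^2$, $5ab$, $2a^3+3b^2$. After rescaling, the leading algebra is thus $B_{233}$, $B_{234}$ or $B_{235}$, and \ref{star} applies.
\end{proof}

The following is the main result of this section, and it implies \ref{introA}.

\begin{thm}\label{main}
For $f\in\n^2$, exactly one of the following holds.
\begin{enumerate}
\item $f$ is equivalent to a potential in \ref{ade}, and $\Jac(f)$ is noetherian with $\Jdim\le1$.
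\item $f$ is equivalent to a parabolic potential. Then $\gr\Jac(f)=B$, and $\Jac(f)$ is a noetherian domain of global dimension three with $\Jdim=3$.
\item $\Jac(f)$ has exponential growth, and is neither left nor right noetherian.
\end{enumerate}
\end{thm}
\begin{proof}
The properties in (2) follow from \ref{six} and \ref{lift}, and the last clause of (3) from \ref{noeth}. We show that the cases are exhaustive.

By the Splitting Lemma assume $f\in\n^3$, with $d\ge2$. If $d\ge3$, or $d=2$ and $f\in\n^4$, then either $f$ has Type P or X, or \ref{deg1}(1,2) applies. By \ref{ade}(1), we are left with $f\in x^3+\n^4$ in two variables. All coefficients below are those of cyclic words.

\emph{Suppose that $y^4$ occurs.} By \ref{transversal} with $T=\emptyset$ and weights $(4,3)$, we have $f\cong x^3+y^4+h(a,b)$ with $h$ of order at least two. Outside \ref{ade}(4), neither $a^2$ nor $ab$ occurs, and at most one of $a^3$ and $b^2$ does.

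If $a^3$ occurs, then $h$ has degree at least three in $x$. So $f$ has Type L, or \ref{deg2}(2) applies. If $a^3$ does not occur, then
\[
h=\beta b^2+\gamma a^2b+\delta a^4+(\text{degree}\ge5\text{ in }y).
\]
This has Type M unless $\gamma=\beta\delta=0$. In that case \ref{deg2}(1) applies if $\beta\ne0$, and \ref{deg1}(4) applies if $\beta=0$.

\emph{Suppose that $xy^3$ occurs, but not $y^4$.} This is \ref{ade}(2).

\emph{Suppose that $y^5$ occurs, but neither $y^4$ nor $xy^3$.} By \ref{transversal} with weights $(5,3)$, we have $f\cong x^3+y^5+h$, where $h$ has order at least two in $xy,xy^2,xy^3$. If $(xy)^2$ occurs, this is \ref{ade}(3). If not, but $xyxy^2$ occurs, then $f$ has Type K. Otherwise $h\in\n^6$, and \ref{deg1}(4) applies.

\emph{Suppose that none of $y^4$, $xy^3$, $y^5$ occurs.} Then $f$ has weight at least $6$ for weights $(2,1)$. A substitution $x\mapsto x+\lambda y^2$ removes $x^2y^2$. So $f$ has Type J, or \ref{deg1}(3) applies.
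\end{proof}

\begin{cor}\label{jet}
The case of \ref{main} to which $f$ belongs depends only on its $9$-jet. It is not determined by the $8$-jet.
\end{cor}
\begin{proof}
The Splitting Lemma respects $9$-jets, and the proof above inspects only words of length at most nine. Adding an element of $\n^{10}$ to $x^3+y^4+h$ and reducing it by \ref{transversal} changes $h$ only in $\n^{10}$. For $x^3+y^5+h$ it changes $h$ only in $\n^9$, and there only words of length at most five were inspected. The other cases are immediate. Finally, $x^3+y^4+(xy)^3$ falls under (3), whereas $x^3+y^4+(xy)^3+(xy^2)^3$ has Type L.
\end{proof}

\section{Elliptic Normal Forms}\label{s:nf}

This section proves \ref{introB}(2). Let $f_0$ have Type P, X or J. Then $B$ is $3$-Calabi--Yau with $H_B=\prod(1-t^{a_i})^{-1}$, where $(a_i)=(1,1,1)$, $(1,1,2)$ or $(1,2,3)$.

We assume that $B$ has a central nonzerodivisor $\Omega$ of degree $N$ such that $S=B/(\Omega)$ is a twisted homogeneous coordinate ring $\bigoplus H^0(E,\cL_n)$, with $E$ smooth elliptic and $\sigma$ of infinite order. This holds for very general $f_0$ \cite{ATV,St,EG}. The formulas in the next lemma are found in \cite{VdB1,EG}; we include the argument in the form needed here.

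\begin{lemma}\label{hh}
Write $\Eu$ for the Euler derivation, and $W=(B/[B,B])_{>0}$.
\begin{enumerate}
\item The centre of $B$ is $Z=\C[\Omega]$, and $\HH^1(B)=Z\cdot\Eu$.
\item Cyclic differentiation gives a bijection $\kappa\colon W\to\HH^2(B)$ of degree $-N$. It commutes with multiplication by $\Omega$, up to a nonzero scalar in each degree.
\item $W$ is a free $Z$-module of rank $\mu=8,9,10$, with generators in degrees $1,\dots,N$.
\end{enumerate}
\end{lemma}
\begin{proof}
The graded quotient ring of $S$ is $\C(E)[\tau^{\pm1};\sigma]$, whose centre is $\C$. So $Z=\C[\Omega]$. Let $D\colon B\to S$ be a nonzero derivation of degree $n$. Then $n>-N$, and $D(\Omega)$ is central of positive degree, hence zero. So $D$ is a derivation of $S$, and extends to the quotient ring.

If $n\neq0$, then $D$ is inner on $\C(E)$, since $\sigma^n\ne1$. The relation $\tau\varphi=\sigma^*(\varphi)\tau$ shows that $D$ is determined by this restriction. Thus $D=[\varphi\tau^n,-]$ for a rational section $\varphi$ of $\cL_n$. Suppose that $\varphi$ has a pole at $o$. For $j\gg0$ the section $\sigma^{j*}\varphi$ is regular at $o$, so $D(s)=\varphi\,\sigma^{n*}s-s\,\sigma^{j*}\varphi$ has a pole there for general $s\in S_j$. This is impossible, so $D$ is inner on $S$.

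If $n=0$, then $\exp(\C D)$ acts on $E$ preserving an ample line bundle, and so acts trivially. Then $D$ multiplies each finite dimensional space $S_j$ by a rational function, which must be constant. Hence $D\in\C\Eu$.

Thus $\HH^1(B,S)=\C\Eu$. The sequence $0\to B(-N)\to B\to S\to0$ now gives (1), and shows that $\Omega$ acts injectively on $\HH^2(B)$.

Use the duality $\HH^i(B)\cong\HH_{3-i}(B)(N)$ of \cite{VdB2}, under which $\kappa$ is Connes' operator. By the Cartan homotopy formula, contraction with $\Eu$ gives an exact $Z$-linear sequence
\[
0\to\HH_3\to\HH_2\to\HH_1\to W\to0.
\]
The first map is bijective by (1), so the last is too. It inverts $\kappa$ up to multiplication by the degree, which proves (2) and the freeness in (3).

The reduced cyclic homology therefore consists of $W$ in degree $0$ and $Z(-N)$ in degree $2$. Its Euler characteristic is determined by $H_B$, and equals $\sum t^{a_i}/(1-t^{a_i})$ \cite{Ig}. So the generators of $W$ are counted by
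\[
\sum_it^{a_i}\,\frac{1-t^N}{1-t^{a_i}}-t^N,
\]
which gives (3).
\end{proof}

Choose homogeneous polynomials lifting $\Omega$ and a $Z$-basis $m_1,\dots,m_\mu$ of $W$, listed by increasing degree. The $\Omega^km_i$ with $k\ge1$ form a basis of $W_{>N}$. Order them lexicographically by $(k,i)$, which refines the order by weight. Call $h=\sum\varphi_i(\Omega)m_i$, with $\varphi_i\in s\C[\![s]\!]$, \emph{reduced} if $h=0$ or if the series $\varphi_i$ contributing its first term is a monomial.

By \ref{lift}, all Jacobi algebras with principal part $f_0$ have associated graded $B$. Call an isomorphism between two of them \emph{strict} if it is filtered and induces the identity on $B$.

\begin{thm}\label{nf}
Every Jacobi algebra with principal part $f_0$ is strictly isomorphic to $\Jac(f_0+h)$ for exactly one reduced $h$. The isomorphism classes are the orbits of the graded automorphism group of $B$ on the set of reduced $h$. This group contains the weighted rescalings with finite index.
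\end{thm}
\begin{proof}
Fix a graded linear section of the map from the free algebra to $B$. By \ref{lift} it identifies $\Jac(f_0+h)$ with the completion of $B$, equipped with a deformed product $*_h$. Say that a term of a product or linear map has \emph{order} $n$ if it raises weight by $n$, and that terms of $h$ of weight $N+n$ have order $n$. If $h'-h$ begins with $v$ in order $n$, then $*_{h'}-*_h$ begins in order $n$ with a cocycle of class $\kappa(v)$, up to a fixed sign.

Suppose that $h$ begins with $v$ in order $m$. For $k\ge1$, the automorphism $\exp(\lambda\Omega^k\Eu)$ of the undeformed algebra first changes $*_h$ in order $m+kN$. The change is $\lambda$ times the Gerstenhaber bracket
\begin{equation}\label{br}
[\Omega^k\Eu,\kappa(v)]=\pm m\,\Omega^k\kappa(v)\pm[\Omega^k,\kappa(v)]\smile\Eu.
\end{equation}
The last term vanishes, since $[\Omega^k,\kappa(v)]\in\HH^1=Z\cdot\Eu$ and $\Eu\smile\Eu=0$. So \eqref{br} is a nonzero multiple of $\kappa(\Omega^kv)$.

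\emph{Existence.} Suppose that the given product agrees with $*_h$ below order $n$, where $h$ is reduced and has only terms of order less than $n$. In order $n$ the difference is a cocycle, of class $\kappa(v')$ say. If $n=m+kN$, use \eqref{br} to remove from $v'$ the basis element that is $\Omega^k$ times the first basis element occurring in $h$. Now add $v'$ to $h$, and remove the remaining coboundary by a linear change of order $n$. This process converges.

\emph{Uniqueness.} Let $\phi$ be a strict isomorphism from $*_h$ to $*_{h'}$, where $h$ and $h'$ are reduced and first differ in order $n$. If a strict isomorphism begins in an order up to which two products agree, then its first term is a derivation of $B$. By \ref{hh}(1), it can be removed using an inner automorphism and some $\exp(\lambda\Omega^k\Eu)$.

Repeating this, we may assume that $\phi=\phi'\psi$, with the following properties. The map $\psi$ is a product of such exponentials, beginning with $\lambda\Omega^k\Eu$ where $\lambda\neq0$, or else $\psi=1$ and $k=\infty$. The map $\phi'$ is the identity below order $n_0=\min(n,m+kN)$, where $m=\infty$ if $h=0$.

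Compare cohomology classes in order $n_0$. If $n<m+kN$, injectivity of $\kappa$ shows that $h$ and $h'$ agree in order $n$, which is false. Otherwise $h$ and $h'$ have the same first term, and by \eqref{br} their difference in order $n_0$ is a nonzero multiple of $\Omega^kv$. This is impossible, since both are reduced.

\emph{Arbitrary isomorphisms.} In Types P and X the weight filtration is the radical filtration. In Type J it is generated by $\J$ and $\C x+\J^2$, and $x$ spans the only line in $\J/\J^2$ whose square vanishes in $\J^2/\J^3$. So every isomorphism is filtered, and induces a graded automorphism of $B$. By \ref{hh}(1), the group of these has Lie algebra $\C\Eu$.
\end{proof}

\end{document}
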